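# Hecke translates of thin subgroups and property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be an arithmetic lattice in a simple Lie group, and $\Delta$ a subgroup which is not virtually solvable. We show that killing one suitable Hecke translate of $\Delta$ in $\Gamma$ leaves a group with Kazhdan's property (T). It follows that every infinite subgroup of an arithmetic lattice of the first type in $\mathrm{SU}(n,1)$ virtually maps onto $\mathbb Z$, and that congruence completions of Picard modular groups are not profinite completions of finitely generated groups. This answers two questions of McReynolds and Spitler.

## 1. Introduction

### 1.1. Statement of the main theorem

Let $F$ be a totally real field, $E$ a totally imaginary quadratic extension of $F$, and $V$ a hermitian space over $E$ of dimension $n+1\ge 3$. Assume that $V$ has signature $(n,1)$ at one real place of $F$ and is definite at the others. The lattices of $\mathrm{SU}(n,1)$ commensurable with the arithmetic subgroups of $\mathrm{SU}(V)$ are said to be *of the first type*. For $F=\mathbb Q$ and $n=2$ they are the Picard modular groups.

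By Kazhdan and Shimura, these lattices have congruence subgroups which map onto $\mathbb Z$. The homomorphisms come from theta series, and their construction does not say whether they survive on a given subgroup of infinite index. McReynolds and Spitler met this problem while studying which profinite groups are *realizable*, that is, isomorphic to the profinite completion of a finitely generated group.

**Question 1.1** ([MS, Remark 1.4 (3)]). *Let $\Gamma$ be a Picard modular group.*

*(a) Does every finitely generated Zariski dense subgroup of $\Gamma$ have a finite index subgroup mapping onto $\mathbb Z$?*

*(b) Is the congruence completion of $\Gamma$ realizable?*

We deduce the answers from a statement about general arithmetic lattices. Let $\mathbf G$ be a simply connected, absolutely almost simple group over a number field $F$, noncompact at exactly one archimedean place. Let $p$ be a prime such that $\mathbf G(F\otimes\mathbb Q_p)$ is noncompact; this excludes finitely many primes. Let $\Lambda\subset \mathbf G(F)$ be the group of points integral away from $p$ (see §2.1).

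**Theorem 1.2.** *Let $\Gamma\subset\mathbf G(F)$ be an arithmetic subgroup, and $\Delta\subset\Gamma$ a subgroup which is not virtually solvable. For $g\in\Lambda$, let $Q_g$ be the quotient of $\Gamma$ by the normal closure of $\Gamma\cap g\Delta g^{-1}$.*

*(i) There is $g\in\Lambda$ such that $Q_g$ has property (T).*

*(ii) If $\Delta$ is Zariski dense in $\mathrm{Res}_{F/\mathbb Q}\mathbf G$, then $Q_g$ has property (T) for every $g\in\Lambda$ such that $[\Gamma:\Gamma\cap g^{-1}\Gamma g]$ is large enough.*

*In particular, for such $g$ the restriction $H^1(\Gamma,\mathbb R)\to H^1(\Gamma\cap g\Delta g^{-1},\mathbb R)$ is injective.*

The group $\Gamma$ need not be cocompact or congruence, and $\Delta$ need not be finitely generated or geometrically finite.

**Theorem 1.3.** *Let $\Delta$ be an infinite subgroup of a lattice of the first type in $\mathrm{SU}(n,1)$. Then a finite index subgroup of $\Delta$ maps onto $\mathbb Z$. If $\Delta$ is not virtually solvable, then for every $r$ the intersection of $\Delta$ with some congruence subgroup maps onto $\mathbb Z^r$.*

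**Theorem 1.4.** *(i) Let $V$ be a hermitian space of dimension $3$ over an imaginary quadratic field. No compact open subgroup of $\mathrm{SU}(V)(\mathbb A_f)$ is realizable.*

*(ii) Let $\mathbf H$ be a quasi-split, simply connected, absolutely almost simple group over a number field $k$. Then $\mathbf H(\mathbb A_{k,f})$ has a realizable compact open subgroup if and only if $\sum_{v\mid\infty}\operatorname{rank}_{k_v}\mathbf H\ge 2$.*

So the answer to (a) is yes, and the answer to (b) is no. Part (i) of Theorem 1.4 was the only missing case of part (ii); the case of $\mathrm{SL}_2$ in rank one is [MS, Theorem 1.3].

When $\Delta$ is itself an arithmetic subgroup of a suitable algebraic subgroup, injectivity of the restriction to the collection of all its Hecke translates is the Lefschetz property studied in [Od], [CV], [Ve1] and [Be]. Those arguments use the locally symmetric space of finite volume attached to $\Delta$, and a thin group has none.

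For real hyperbolic lattices defined by quadratic forms, the first assertion of Theorem 1.3 follows from virtual embeddings in right-angled Coxeter groups [BHW]. Cocompact lattices of $\mathrm{SU}(n,1)$ admit no such embeddings [Py]. The same assertion was known for the particular complex hyperbolic lattices which Agol and Stover proved to be RFRS [AS].

### 1.2. The method

**1.2.1.** Gromov [Gr] and Silberman [Si] showed that if the edges of an expander are labelled at random by elements of a free group, and the words read along its cycles are killed, then the quotient has property (T). We use the same mechanism, with an arithmetic labelling in place of the random one.

The group $\Delta$ has finite orbits on the homogeneous space $\Gamma\backslash G$, made of Hecke points. The edges of their Schreier graphs are naturally labelled by elements of $\Gamma$, and the words read along cycles form a Hecke translate of $\Delta$. Expansion comes from the super-approximation theorem of Salehi Golsefidy [SG]. Randomness is replaced by the equidistribution of Hecke points, whose use in spectral questions goes back to Burger and Sarnak [BS].

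**1.2.2.** Suppose that the quotients attached to a sequence of equidistributed orbits all fail to have (T). Each then carries a harmonic cocycle. In the limit we get a one-parameter family of unitary representations of $\Gamma$, without invariant vectors, which degenerates to the trivial representation. We induce this family to $G$. Expansion forces one matrix coefficient to stay close to $1$ on the whole of $\Delta$, contradicting the Howe–Moore theorem.

**1.2.3.** If $\Gamma$ is not congruence, our graphs are only coverings of bounded degree of expanders, and such coverings need not be expanders. We show that they have a bounded number of small eigenvalues, which is enough for the limit argument.

### 1.3. Generalizations

Theorem 1.3, without the congruence condition, holds for every arithmetic lattice with positive virtual first Betti number. There is a similar statement for free quotients (Proposition 7.1).

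The hypothesis on $\Delta$ in Theorem 1.2 cannot be dropped: if $\Delta$ is virtually polycyclic of Hirsch length less than $b_1(\Gamma)$, none of the restriction maps is injective.

We do not decide realizability for the lattices of $\mathrm{SU}(2,1)$ defined by division algebras, whose virtual first Betti number is unknown, nor for those of $\mathrm{Sp}(2,1)$, which already have property (T).

### 1.4. Plan of the article

Part 2 fixes notations, and part 3 states the known results that we use. Part 4 constructs equidistributed finite orbits, and part 5 studies their spectrum. Theorem 1.2 is proved in part 6, Theorem 1.3 in part 7, and Theorem 1.4 in part 8.

## 2. Notations and conventions

### 2.1. Arithmetic groups

In parts 2 to 7, $\mathbf G$ and $p$ are as in Theorem 1.2, and $G$ is the group of points of $\mathbf G$ at the noncompact archimedean place. It is a connected Lie group with finite centre and simple Lie algebra. We regard $\mathbf G(F)$ as a subgroup of $G$.

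Put $\mathbf R=\mathrm{Res}_{F/\mathbb Q}\mathbf G$ and fix an embedding $\mathbf R\subset \mathrm{GL}_N$ over $\mathbb Q$. Zariski closures are taken there. Set
$$\Gamma(1)=\mathbf G(F)\cap \mathrm{GL}_N(\mathbb Z),\qquad \Lambda=\mathbf G(F)\cap \mathrm{GL}_N(\mathbb Z[1/p]),$$
and let $\Gamma(q)$ be the kernel of reduction modulo $q$ on $\Gamma(1)$. A subgroup of $\mathbf G(F)$ is *arithmetic* if it is commensurable with $\Gamma(1)$, and *congruence* if moreover it contains some $\Gamma(q)$.

Arithmetic subgroups are finitely generated lattices of $G$, Zariski dense in $\mathbf R$ and commensurated by $\mathbf G(F)$ [PlR, Chapter 4]. By strong approximation [PlR, Theorem 7.12], $\Lambda$ is dense in $G$.

### 2.2. Finite $\Delta$-sets

Let $\Delta$ have a finite symmetric generating set $S$, with word length $|\cdot|$. Let $O$ be a finite right $\Delta$-set with its uniform probability measure. The group $\Delta$ acts on functions from $O$ to a Hilbert space by $(\delta f)(x)=f(x\delta)$. Put
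$$L=1-\frac1{|S|}\sum_{s\in S}s,\qquad \mathcal E(f)=\langle Lf,f\rangle=\frac1{2|S|}\sum_{s\in S}\|sf-f\|^2 .$$
We say that $O$ *has gap* $\lambda$ if $\mathcal E(f)\ge\lambda\|f\|^2$ for all $f$ of mean zero. This property passes to quotients of $O$.

### 2.3. Functions of negative type

A function on a group is *of negative type* if it has the form $\psi(\gamma)=\|b(\gamma)\|^2$, where $b$ is a $1$-cocycle with values in a unitary representation. Then $\psi(\gamma^{-1}\gamma')^{1/2}$ is a pseudo-distance. Pointwise limits of such functions are of negative type, and $e^{-t\psi}$ is positive definite for every $t>0$ (Schoenberg). See [BHV, §2.10 and Appendix C].

## 3. Recollections

### 3.1. Decay of coefficients

**Theorem 3.1** (Howe–Moore [HM]). *If a unitary representation of $G$ has no nonzero invariant vector, its matrix coefficients tend to $0$ at infinity.*

In particular, an element of infinite order of a lattice $\Gamma$ acts on $\Gamma\backslash G$ as a mixing, hence ergodic, transformation.

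### 3.2. Super-approximation

**Theorem 3.2** (Salehi Golsefidy [SG]). *Let $\Delta\subset \mathrm{GL}_N(\mathbb Z)$ be an infinite group generated by a finite symmetric set, whose Zariski closure is connected and perfect. There is $\lambda>0$ such that, for all $j$, the image of $\Delta$ in $\mathrm{GL}_N(\mathbb Z/p^j)$ is a $\Delta$-set with gap $\lambda$.*

The following standard lemma reduces us to this situation.

**Lemma 3.3.** *Let $\Delta\subset \mathrm{GL}_N(\mathbb Z)$ be a group which is not virtually solvable. It contains a finitely generated subgroup whose Zariski closure $P$ is connected, perfect and nontrivial. If the closure of $\Delta$ is connected and perfect, one can take $P$ equal to it.*

*Proof:* Replace $\Delta$ by a finite index subgroup, and then by a high enough term of the derived series. Its closure $P$ is now connected, perfect and nontrivial.

Choose a finitely generated subgroup $\Delta_1$ whose closure has maximal dimension, and let $P_1$ be the identity component of that closure. The closure of any larger finitely generated subgroup has the same identity component. So $P_1$ is normal in $P$, and the image of $\Delta$ in $(P/P_1)(\mathbb Q)$ is locally finite.

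Finite subgroups of $\mathrm{GL}_M(\mathbb Q)$ have order bounded in terms of $M$, so this image is finite. It is dense in the connected group $P/P_1$, whence $P_1=P$. $\square$

### 3.3. Harmonic cocycles

Shalom [Sha, Theorem 6.1], extending work of Mok and of Korevaar and Schoen, proved that a finitely generated group without property (T) has a unitary representation with nonzero reduced first cohomology. We use this in the following form.

**Lemma 3.4.** *Let $\Sigma$ be a finite symmetric generating set of a group $\Gamma$, and $Q$ a quotient of $\Gamma$ without property (T). There is a function $\psi$ of negative type on $Q$ such that*
$$\frac1{|\Sigma|}\sum_{s\in\Sigma}\psi(\gamma s)=\psi(\gamma)+1\qquad\text{for all }\gamma\in\Gamma. \tag{1}$$

*Proof:* Let $\pi$ be a representation of $Q$ given by Shalom's theorem. Its cocycles form a Hilbert space, with squared norm $|\Sigma|^{-1}\sum_s\|b(s)\|^2$, in which the coboundaries are not dense. Choose $b$ of norm $1$ orthogonal to them.

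As $\pi(s)^{-1}b(s)=-b(s^{-1})$, this orthogonality means that $\sum_s b(s)=0$. Expanding the square of the norm of $b(\gamma s)=b(\gamma)+\pi(\gamma)b(s)$ gives (1) for $\psi=\|b\|^2$. $\square$

### 3.4. Theta series

**Theorem 3.5** (Kazhdan [Ka], Shimura [Shi]; see also [BW, Chapter VIII]). *For $V$ as in §1.1, some congruence subgroup of $\mathrm{SU}(V)$ has positive first Betti number.*

## 4. Equidistributed finite orbits

### 4.1. Setting

Until the end of §6.2, $\Gamma$ is a subgroup of finite index $D$ in $\Gamma(1)$. The subgroup $\Delta\subset\Gamma$ has a finite symmetric generating set $S$, and its Zariski closure is connected, perfect and nontrivial. Being an infinite subgroup of $\mathrm{GL}_N(\mathbb Z)$, it contains an element $\delta_0$ of infinite order.

Let $X=\Gamma\backslash G$, with base point $x_0$ and invariant probability measure $m$. For $g\in\Lambda$, the orbit $O(g)=x_0g\Delta$ is finite. A sequence of finite subsets of $X$ is *equidistributed* if their uniform measures converge weakly to $m$.

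### 4.2. Hecke measures

The next lemma is a weak form of the equidistribution of Hecke points ([BS], [COU]).

**Lemma 4.1.** *There are right $\Gamma$-invariant probability measures $\nu_k$, with finite support in $x_0\Lambda$, which converge weakly to $m$.*

*Proof:* For $a\in\Lambda$ put $\Gamma_a=\Gamma\cap a^{-1}\Gamma a$ and
$$T_af(x)=\frac1{[\Gamma:\Gamma_a]}\sum_{\gamma\in\Gamma_a\backslash\Gamma}f(a\gamma x).$$
Normalize all invariant measures to have mass $1$. Then $T_a$ is the isometry $f\mapsto f(a\,\cdot)$ from $L^2(X)$ to $L^2(\Gamma_a\backslash G)$, followed by the orthogonal projection onto $L^2(X)$. So $T_a$ is a contraction preserving integrals, and $T_af=f$ implies $f(a\,\cdot)=f$. Let $\mathcal C$ be the convex hull of the products of the $T_a$.

Take $f_1,\dots,f_r\in C_c(X)$ and put $f=(f_i-\int f_i\,dm)_i\in L^2(X)^r$. The element of least norm in the closure of $\mathcal Cf$ is unique, hence fixed by every $T_a$. As a function on $G$ it is therefore left invariant under the dense subgroup $\Lambda$. So it is constant, and it is zero because its integral is zero. Thus $\inf_{T\in\mathcal C}\|Tf\|_2=0$.

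Given $\varepsilon>0$, choose a neighbourhood $U$ of $1$ in $G$ such that $|f(xu)-f(x)|\le\varepsilon$ for $x\in X$ and $u\in U$. Each $T\in\mathcal C$ is an average of left translations, so $Tf$ satisfies the same inequality. Hence
$$|Tf(x_0)|\le\varepsilon+m(x_0U)^{-1/2}\,\|Tf\|_2 ,$$
which is at most $2\varepsilon$ for a suitable $T$.

The linear form $h\mapsto Th(x_0)$ is a probability measure with finite support in $x_0\Lambda$. It is $\Gamma$-invariant, because $T$ commutes with right translations and $\Gamma$ fixes $x_0$. It remains to let $\varepsilon\to0$ and to let the $f_i$ run through a countable dense subset of $C_c(X)$. $\square$

### 4.3. Choice of the orbits

**Proposition 4.2.** *(i) There are $g_k\in\Lambda$ such that the $O(g_k)$ are equidistributed.*

*(ii) If $\Delta$ is Zariski dense in $\mathbf R$, this holds for every sequence $g_k\in\Lambda$ with $[\Gamma:\Gamma\cap g_k^{-1}\Gamma g_k]\to\infty$.*

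*Proof:* (i) Let $P_k$ be the orthogonal projection of $L^2(\nu_k)$ onto the $\Delta$-invariant functions. Thus $P_kf(x)$ is the mean of $f$ over $x\Delta$.

Let $f$ be bounded and continuous, with $\int f\,dm=0$, and put $A_jf=j^{-1}\sum_{i<j}\delta_0^if$. Since $P_kf=P_kA_jf$,
$$\limsup_k\|P_kf\|_{L^2(\nu_k)}\le\lim_k\|A_jf\|_{L^2(\nu_k)}=\|A_jf\|_{L^2(m)} .$$
The right side tends to $0$ as $j\to\infty$, since $\delta_0$ is ergodic.

Let $(f_i)$ be dense in the unit ball of $C_c(X)$. By the above, the function $\sum_i2^{-i}\,|P_kf_i-\int f_i\,dm|^2$ has $\nu_k$-integral tending to $0$. Take for $x_0g_k$ a point of the support of $\nu_k$ at which this function is minimal.

(ii) By Eskin and Oh [EO], for any arithmetic subgroup of a $\mathbb Q$-simple group which is noncompact over $\mathbb R$, Hecke orbits whose degree tends to infinity are equidistributed. This applies to the sets $Y_k=x_0g_k\Gamma$. We claim that $|Y_k|/|O(g_k)|$ is bounded.

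The Lie algebra of the closure of $\Delta$ in $\mathbf R(\mathbb Q_p)=\prod_{w\mid p}\mathbf G(F_w)$ is an ideal, by Zariski density. It contains each simple factor, because $\Delta$ has infinite image in each $\mathbf G(F_w)$. So this closure has finite index, say $c$, in the closure of $\Gamma(1)$.

The stabilizer of $\Gamma(1)g_k\in\Gamma(1)\backslash G$ contains some $\Gamma(p^j)$. Hence the $\Delta$-orbit of this point fills at least a proportion $1/c$ of its $\Gamma(1)$-orbit. As $X\to\Gamma(1)\backslash G$ has degree $D$, we get $|Y_k|\le cD\,|O(g_k)|$.

The uniform measures on the $O(g_k)$ are therefore tight, and each of their limits is a $\Delta$-invariant probability measure bounded by $cD\,m$. By ergodicity it equals $m$. $\square$

## 5. Spectrum of the orbits

### 5.1. Small eigenvalues of a covering

**Lemma 5.1.** *Given $D$ and $\lambda>0$, there are $\varepsilon>0$ and $M$ with the following property. Let $O\to O_1$ be a map of finite transitive $\Delta$-sets whose fibres have $d\le D$ elements, and suppose that $O_1$ has gap $\lambda$. Then $L$ has at most $M$ eigenvalues in $[0,\varepsilon]$ on $O$, counted with multiplicity.*

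*Proof:* Let $Z_1,Z_2,\dots$ be independent standard Gaussian variables, and put
$$a_j=\mathbb E\Big[\Big(\tfrac1j\textstyle\sum_{i\le j}Z_i^2\Big)^{1/2}\Big].$$
We have $a_j<1$ and $a_j\to1$. Choose $\varepsilon>0$ with $(1-\varepsilon/\lambda)^{1/2}>a_D$.

For a real function $f$ on $O$, define a function on $O_1$ by
$$f^\sharp(y)=\Big(\frac1d\sum_{x\mapsto y}f(x)^2\Big)^{1/2}.$$
Then $\|f^\sharp\|=\|f\|$. Each $s\in S$ maps the fibre of $y$ bijectively onto the fibre of $ys$, so the triangle inequality gives $\mathcal E(f^\sharp)\le\mathcal E(f)$.

Let $W$ be the real span of the eigenfunctions with eigenvalue at most $\varepsilon$, and let $r=\dim W$. For $f\in W$, the variance of $f^\sharp$ is at most $(\varepsilon/\lambda)\|f\|^2$. Hence
$$\operatorname{mean}(f^\sharp)\ge(1-\varepsilon/\lambda)^{1/2}\,\|f\|. \tag{2}$$

Now let $f$ be a standard Gaussian vector of $W$, so that $\mathbb E\|f\|=a_r\sqrt r$. For fixed $y$, the quantity $f^\sharp(y)^2$ is a nonnegative quadratic form in $f$ of rank at most $D$. It therefore has the law of $\sum_{i\le D}\alpha_iZ_i^2$ for some $\alpha_i\ge0$. Put $v(y)=\sum_i\alpha_i$. The mean of $v$ over $O_1$ is $\mathbb E\|f\|^2=r$.

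Averaging over the cyclic permutations of the $\alpha_i$, and using the concavity of the square root, we get $\mathbb Ef^\sharp(y)\le a_D\,v(y)^{1/2}$. Taking expectations in (2) gives
$$(1-\varepsilon/\lambda)^{1/2}\,a_r\sqrt r\ \le\ a_D\operatorname{mean}(v^{1/2})\ \le\ a_D\sqrt r .$$
So $a_r\le a_D(1-\varepsilon/\lambda)^{-1/2}<1$, which bounds $r$. $\square$

### 5.2. An asymptotic Poincaré inequality

**Proposition 5.2.** *Let $(g_k)$ be a sequence in $\Lambda$. After passing to a subsequence, there are $C>0$ and $\eta_k\to0$ such that*
$$\|\delta f-f\|\le C\,\mathcal E(f)^{1/2}+\eta_k\,|\delta|\,\|f\| \tag{3}$$
*for all $k$, all $\delta\in\Delta$ and all functions $f$ from $O(g_k)$ to a Hilbert space.*

*Proof:* Let $O_1$ be the image of $O(g_k)$ in $\Gamma(1)\backslash G$. The denominators of $g_k^{\pm1}$ are powers of $p$, so $g_k\Gamma(p^j)g_k^{-1}\subset\Gamma(1)$ for some $j$. Hence $O_1$ is a quotient of the image of $\Delta$ in $\mathrm{GL}_N(\mathbb Z/p^j)$, and by Theorem 3.2 it has a gap independent of $k$.

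By Lemma 5.1, $L$ has a bounded number of eigenvalues in $[0,\varepsilon]$ on $O(g_k)$. Pass to a subsequence along which their number is constant and each of them converges. After discarding finitely many terms, there are $\theta>0$ and $\theta_k\to0$, with $\theta_k<\theta$, such that the spectrum of $L$ on $O(g_k)$ lies in $[0,\theta_k]\cup[\theta,2]$.

Write $f=f'+f''$ accordingly. Then
$$\|\delta f'-f'\|\le|\delta|\max_{s\in S}\|sf'-f'\|\le|\delta|\,(2|S|\theta_k)^{1/2}\|f\|,$$
$$\|\delta f''-f''\|\le2\|f''\|\le2\,\theta^{-1/2}\mathcal E(f)^{1/2}.$$
Adding these inequalities gives (3). $\square$

## 6. Construction of the Kazhdan quotients

### 6.1. The labelling

The map $G\to X$ is a covering. Choose a Borel section $\sigma$ which is continuous on an open subset of full measure, and put
$$\beta(x,h)=\sigma(x)\,h\,\sigma(xh)^{-1}\in\Gamma\qquad(x\in X,\ h\in G).$$
We have $\beta(x,hh')=\beta(x,h)\,\beta(xh,h')$.

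**Lemma 6.1.** *(i) For $g\in\Lambda$ there is a map $w:O(g)\to Q_g$ such that, for $x\in O(g)$ and $\delta\in\Delta$, the image of $\beta(x,\delta)$ in $Q_g$ is $w(x)^{-1}w(x\delta)$.*

*(ii) Suppose that the $O(g_k)$ are equidistributed, and fix $\delta\in\Delta$. The law of $\beta(\cdot,\delta)$ on $O(g_k)$ converges in $\ell^1(\Gamma)$ to its law on $(X,m)$.*

*Proof:* (i) Put $y=x_0g$. If $\delta\in\Delta$ fixes $y$, then $g\delta g^{-1}$ lies in $\Gamma\cap g\Delta g^{-1}$. The element $\beta(y,\delta)=\sigma(y)\delta\sigma(y)^{-1}$ is conjugate to it in $\Gamma$, so it is trivial in $Q_g$. By the cocycle relation, the image of $\beta(y,\delta)$ in $Q_g$ depends only on $y\delta$, for arbitrary $\delta\in\Delta$. Call it $w(y\delta)$. The required identity is again the cocycle relation.

(ii) The function $\beta(\cdot,\delta)$ is locally constant on an open set of full measure. Its level sets thus have $m$-negligible boundary, and the laws converge pointwise on $\Gamma$. As they all have mass $1$, they converge in $\ell^1(\Gamma)$. $\square$

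### 6.2. Passage to the limit

**Proposition 6.2.** *Let $g_k\in\Lambda$ be such that the $O(g_k)$ are equidistributed. Then $Q_{g_k}$ has property (T) for all large $k$.*

*Proof:* Suppose not. Passing to a subsequence, we may assume that no $Q_{g_k}$ has (T), and that (3) holds.

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$. Let $\psi_k$ be the function on $Q_{g_k}$ given by Lemma 3.4, regarded also as a function on $\Gamma$. Taking $\gamma=1$ in (1) gives $\psi_k\le|\Sigma|$ on $\Sigma$. By the triangle inequality, $(\psi_k(\gamma))_k$ is bounded for each $\gamma$. After a further extraction, the $\psi_k$ converge pointwise to a function $\psi$ of negative type on $\Gamma$. It still satisfies (1), so it is unbounded.

For $t>0$, let $\pi_t$ be the unitary representation of $\Gamma$, on a space $\mathcal H_t$ with cyclic unit vector $\xi$, such that $\langle\pi_t(\gamma)\xi,\xi\rangle=e^{-t\psi(\gamma)}$.

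We first check that $\pi_t$ has no nonzero invariant vector. Since $\psi^{1/2}$ defines an unbounded pseudo-distance, for each $r$ there are $\gamma_1,\dots,\gamma_r$ with $e^{-t\psi(\gamma_i^{-1}\gamma_j)}\le1/r$ for $i\ne j$. The vector $r^{-1}\sum_i\pi_t(\gamma_i)\xi$ has squared norm at most $2/r$, and it has the same projection onto the invariant vectors as $\xi$. This projection is therefore zero, and $\xi$ is cyclic.

It follows that $\mathrm{Ind}_\Gamma^G\pi_t$ has no nonzero $G$-invariant vector. This representation is realized on $L^2(X,\mathcal H_t)$ by $(hf)(x)=\pi_t(\beta(x,h))f(xh)$. The coefficient of the constant function $\xi$ is
$$\Phi_t(h)=\int_Xe^{-t\psi(\beta(x,h))}\,dm(x).$$
By Theorem 3.1,
$$\Phi_t(h)\to0\quad\text{as }h\to\infty\text{ in }G,\quad\text{for every }t>0. \tag{4}$$

We now bound $\Phi_t$ from below on $\Delta$. As $e^{-t\psi_k}$ is positive definite on $Q_{g_k}$, there are unit vectors $\xi_k(u)$ in a Hilbert space, indexed by $u\in Q_{g_k}$, with
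$$\langle\xi_k(u'),\xi_k(u)\rangle=e^{-t\psi_k(u^{-1}u')}.$$
Let $w_k$ be given by Lemma 6.1 (i), and put $f_k=\xi_k\circ w_k$. Then $\|f_k\|=1$, and for $\delta\in\Delta$,
$$\|\delta f_k-f_k\|^2=\frac2{|O(g_k)|}\sum_{x\in O(g_k)}\Big(1-e^{-t\psi_k(\beta(x,\delta))}\Big).$$
By Lemma 6.1 (ii) and dominated convergence, this tends to $2(1-\Phi_t(\delta))$. Letting $k\to\infty$ in (3), with $\delta$ fixed, we obtain
$$2\big(1-\Phi_t(\delta)\big)\le\frac{C^2}{|S|}\sum_{s\in S}\big(1-\Phi_t(s)\big).$$

The constant $C$ depends neither on $t$ nor on $\delta$. By dominated convergence, the right side tends to $0$ as $t\to0$. So for some $t>0$ we have $\Phi_t\ge1/2$ on all of $\Delta$. Since $\Delta$ is an infinite discrete subgroup of $G$, this contradicts (4). $\square$

### 6.3. End of the proof of Theorem 1.2

Let $\Gamma$ and $\Delta$ be as in the theorem. Put $\Gamma_0=\Gamma\cap\Gamma(1)$, and choose $\Delta_0\subset\Delta\cap\Gamma_0$ by Lemma 3.3. In case (ii), take $\Delta_0$ Zariski dense in $\mathbf R$.

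Propositions 4.2 and 6.2 prove (i) for the pair $(\Gamma_0,\Delta_0)$. They also prove (ii) for this pair, by excluding any sequence of exceptions whose index tends to infinity.

The image of $\Gamma_0$ in $Q_g$ has finite index, and it is a quotient of the group attached to $(\Gamma_0,\Delta_0,g)$. Property (T) passes to quotients and to overgroups of finite index. Moreover,
$$[\Gamma:\Gamma\cap g^{-1}\Gamma g]\le[\Gamma:\Gamma_0]\,[\Gamma_0:\Gamma_0\cap g^{-1}\Gamma_0g].$$
This gives (i) and (ii) for $(\Gamma,\Delta)$. Finally, the kernel of the restriction map is $\mathrm{Hom}(Q_g,\mathbb R)$, which vanishes when $Q_g$ has (T). $\square$

## 7. Betti numbers of subgroups

### 7.1. A general statement

**Proposition 7.1.** *Let $\Delta$ be a subgroup of an arithmetic subgroup of $\mathbf G(F)$, and assume that $\Delta$ is not virtually solvable.*

*(i) Suppose that some arithmetic (resp. congruence) subgroup has positive first Betti number. Then for every $r$ there is an arithmetic (resp. congruence) subgroup $\Gamma'$ such that $\Delta\cap\Gamma'$ maps onto $\mathbb Z^r$.*

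*(ii) If some arithmetic subgroup maps onto the free group of rank $2$, then so does a finite index subgroup of $\Delta$.*

*Proof:* (i) We first show that the first Betti numbers of the arithmetic (resp. congruence) subgroups are unbounded. Results of this kind are due to Borel [Bo] and Venkataramana [Ve2]; here is a proof from Theorem 1.2.

Let $b_1(\Gamma)=b>0$. The group $[\Gamma,\Gamma]$ is Zariski dense in $\mathbf R$, so it is not virtually solvable. By Theorem 1.2 there is $g$ such that no nonzero element of $\mathrm{Hom}(g^{-1}\Gamma g,\mathbb R)$ vanishes on $g^{-1}\Gamma g\cap[\Gamma,\Gamma]$. All elements of $\mathrm{Hom}(\Gamma,\mathbb R)$ vanish there. The restrictions of these two spaces to $\Gamma\cap g^{-1}\Gamma g$ are thus in direct sum, and $b_1(\Gamma\cap g^{-1}\Gamma g)\ge2b$. This group is congruence if $\Gamma$ is.

Now choose $\Gamma$ with a surjection $\phi:\Gamma\to\mathbb Z^r$, and apply Theorem 1.2 to $\Delta\cap\Gamma$. Put $\Gamma'=\Gamma\cap g^{-1}\Gamma g$. The cokernel of
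$$\Delta\cap\Gamma'\longrightarrow\mathbb Z^r,\qquad\delta\longmapsto\phi(g\delta g^{-1}),$$
is an abelian quotient of $Q_g$, so it is finite. The image is therefore isomorphic to $\mathbb Z^r$.

(ii) Apply the last paragraph to a surjection $\phi$ onto the free group of rank $2$, followed by abelianization. The group $\phi(g(\Delta\cap\Gamma')g^{-1})$ is free, and its image in $\mathbb Z^2$ has finite index. So it has rank at least $2$. $\square$

### 7.2. Proof of Theorem 1.3

Take $\mathbf G=\mathrm{SU}(V)$. Passing to a finite index subgroup, we may assume that $\Delta\subset\Gamma(1)$.

If $\Delta$ is not virtually solvable, Theorem 3.5 and Proposition 7.1 (i) give the result. Otherwise $\Delta$ is virtually polycyclic, by Mal'cev's theorem on solvable subgroups of $\mathrm{GL}_N(\mathbb Z)$. Being infinite, it has a finite index subgroup mapping onto $\mathbb Z$. $\square$

## 8. Profinite completions

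### 8.1. Setting

Let $V$ be a hermitian space of dimension $3$ over an imaginary quadratic field $E$, and put $\mathbf G=\mathrm{SU}(V)$. Suppose that a compact open subgroup $K$ of $\mathbf G(\mathbb A_f)$ is the profinite completion of a finitely generated group $\Delta$. We shall map $\Delta$ to a Picard modular group. This step is a special case of [MS, Theorem 1.7]; we include a direct proof.

Replacing $\Delta$ by its image in $K$, and then by a finite index subgroup, we may assume that $K=\prod_qK_q$ and that $\Delta$ is a dense subgroup of $K$. Every homomorphism from $\Delta$ to a profinite group extends continuously to $K$.

For each prime $q$, let $\mathrm{Ad}_q$ be the adjoint representation of $\Delta$ on the Lie algebra $\mathfrak g_q$ of $K_q$. Let $t_q:\Delta\to\mathbb Z_q$ be its trace.

### 8.2. Integrality of the traces

**Lemma 8.1.** *Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_q$. If $\rho:\Delta\to \mathrm{SL}_3(\mathcal O)$ has Zariski dense image in $\mathrm{SL}_3$, then $\operatorname{tr}\mathrm{Ad}\,\rho=t_q$.*

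*Proof:* Extend $\rho$ to $K$. For $\ell\ne q$, the group $\rho(K_\ell)$ is both virtually pro-$\ell$ and virtually pro-$q$, hence finite. It is normalized by a Zariski dense subgroup, hence central. So $\mathrm{Ad}\,\rho$ factors through $K_q$, and $\rho(K_q)$ is infinite.

The differential of $\rho|_{K_q}$ therefore gives a nonzero homomorphism $\mathfrak g_q\otimes\overline{\mathbb Q}_q\to\mathfrak{sl}_3(\overline{\mathbb Q}_q)$. Both algebras are simple of dimension $8$, so it is an isomorphism. It intertwines the two adjoint actions. $\square$

**Lemma 8.2.** *The function $t_q$ takes its values in $\mathbb Z$ and does not depend on $q$.*

*Proof:* Fix a prime $\ell$, and consider $\rho:\Delta\to K_\ell\subset \mathrm{SL}_3(\overline{\mathbb Q}_\ell)$. Its image is Zariski dense and its adjoint trace is $t_\ell$. Its matrix entries generate a finitely generated ring $A$. By Noether normalization, there are an integer $M$ and algebraically independent elements $y_1,\dots,y_d$ such that $A[1/M]$ is finite over $\mathbb Z[1/M][y_1,\dots,y_d]$.

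Let $q\nmid M$. Send the $y_i$ to algebraically independent elements $z_i\in\mathbb Z_q$, and extend this in any way to an embedding $j:\mathrm{Frac}(A)\to\overline{\mathbb Q}_q$. Then $j(A)$ lies in the integers of a finite extension of $\mathbb Q_q$. Lemma 8.1 applies to $j\circ\rho$, and gives
$$j(t_\ell(\delta))=t_q(\delta)\qquad\text{for all }\delta\in\Delta .$$

The right side does not depend on $j$. Varying the extension shows that $t_\ell(\delta)\in\mathbb Q(y_1,\dots,y_d)$. Translating $(z_i)$ by elements of $\mathbb Z^d$ shows that this rational function is constant.

Thus $t_\ell$ is rational valued, and it equals $t_q$ for almost all $q$. As $\ell$ was arbitrary, all the $t_\ell$ coincide. Their common values are rational and integral at every prime. $\square$

### 8.3. End of the proof of Theorem 1.4

(i) By a theorem of Vinberg [Vi, Theorem 1], a Zariski dense subgroup of a semisimple group whose adjoint traces lie in $\mathbb Z$ acts by integer matrices in some basis of the Lie algebra. So Lemma 8.2 gives an absolutely irreducible representation $\alpha:\Delta\to \mathrm{GL}_8(\mathbb Z)$ with trace $t_q$ for every $q$. Having the same character, $\alpha\otimes\mathbb Q_q$ and $\mathrm{Ad}_q$ are isomorphic.

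The Zariski closure of $\alpha(\Delta)$ is therefore isomorphic, over every $\mathbb Q_q$, to the adjoint group of $\mathbf G$. Its simply connected cover $\mathbf G'$ is a $\mathbb Q$-group of type $A_2$, which is inner over $\mathbb Q_q$ exactly when $q$ splits in $E$. Hence $\mathbf G'=\mathrm{SU}(B,\tau)$, where $B$ is a central simple $E$-algebra of degree $3$ and $\tau$ is an involution of the second kind [PlR, §2.3].

Above a split prime $q$, the algebra $B$ splits because $\mathbf G'_{\mathbb Q_q}\simeq \mathrm{SL}_3$. At the other places it splits because it carries $\tau$. So $B\simeq M_3(E)$, and $\mathbf G'=\mathrm{SU}(V')$ for a hermitian space $V'$ over $E$.

Let $\Gamma'\subset\mathbf G'(\mathbb Q)$ be a torsion-free arithmetic subgroup. It maps isomorphically onto an arithmetic subgroup of the adjoint group [PlR, Theorem 4.1]. So a finite index subgroup of the infinite group $\alpha(\Delta)$ embeds in $\Gamma'$. In particular $V'$ is indefinite, and $\Gamma'$ is a Picard modular group.

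By Theorem 1.3, a finite index subgroup of $\Delta$ maps onto $\mathbb Z$. Some open subgroup $\prod_qK'_q$ of $K$ then has a nonzero continuous homomorphism to $\mathbb Z_2$. But such a homomorphism kills $K'_q$ for $q\neq2$, since that group is virtually pro-$q$. It also kills $K'_2$, whose Lie algebra is perfect. This contradiction proves (i).

(ii) If the sum of the archimedean ranks is at least $2$, the congruence kernel of $\mathbf H$ is finite ([Ra]; see [PrR] for the history). Let $\Gamma$ be an arithmetic subgroup, and take an open subgroup of its profinite completion which meets this kernel trivially. It is the profinite completion of a finite index subgroup of $\Gamma$. By strong approximation, it maps isomorphically onto a compact open subgroup of $\mathbf H(\mathbb A_{k,f})$.

A quasi-split group has positive rank at every place. So if the sum is less than $2$, the field $k$ has a single archimedean place, and $\mathbf H$ has rank one there. Either $\mathbf H$ is $\mathrm{SL}_2$ over $\mathbb Q$ or over an imaginary quadratic field, or it is one of the groups in (i). In the first two cases, no compact open subgroup is realizable by [MS, Theorem 1.3]. In the last case this is (i). $\square$

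## References

[AS] I. Agol, M. Stover, *Congruence RFRS towers*, Ann. Inst. Fourier 73 (2023).

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's property (T)*, Cambridge University Press, 2008.

[Be] N. Bergeron, *Lefschetz properties for arithmetic real and complex hyperbolic manifolds*, Int. Math. Res. Not. (2003).

[BHW] N. Bergeron, F. Haglund, D. Wise, *Hyperplane sections in arithmetic hyperbolic manifolds*, J. London Math. Soc. 83 (2011).

[Bo] A. Borel, *Cohomologie de sous-groupes discrets et représentations de groupes semi-simples*, Astérisque 32–33 (1976).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., Amer. Math. Soc., 2000.

[BS] M. Burger, P. Sarnak, *Ramanujan duals II*, Invent. Math. 106 (1991).

[COU] L. Clozel, H. Oh, E. Ullmo, *Hecke operators and equidistribution of Hecke points*, Invent. Math. 144 (2001).

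[CV] L. Clozel, T. N. Venkataramana, *Restriction of the holomorphic cohomology of a Shimura variety to a smaller Shimura variety*, Duke Math. J. 95 (1998).

[EO] A. Eskin, H. Oh, *Ergodic theoretic proof of equidistribution of Hecke points*, Ergodic Theory Dynam. Systems 26 (2006).

[Gr] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).

[HM] R. Howe, C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. 32 (1979).

[Ka] D. Kazhdan, *Some applications of the Weil representation*, J. Analyse Math. 32 (1977).

[MS] D. B. McReynolds, R. Spitler, *Linear representations and profinite completions, II*, arXiv:2612.34979 (2026).

[Od] T. Oda, *A note on the Albanese variety of an arithmetic quotient of the complex hyperball*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[PlR] V. Platonov, A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

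[PrR] G. Prasad, A. Rapinchuk, *Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre*, in Collected papers of John Milnor, vol. V, Amer. Math. Soc., 2010.

[Py] P. Py, *Coxeter groups and Kähler groups*, Math. Proc. Cambridge Philos. Soc. 155 (2013).

[Ra] M. S. Raghunathan, *On the congruence subgroup problem*, Publ. Math. IHÉS 46 (1976); *II*, Invent. Math. 85 (1986).

[SG] A. Salehi Golsefidy, *Super-approximation, II: the $p$-adic case and the case of bounded powers of square-free integers*, J. Eur. Math. Soc. 21 (2019).

[Sha] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).

[Shi] G. Shimura, *Automorphic forms and the periods of abelian varieties*, J. Math. Soc. Japan 31 (1979).

[Si] L. Silberman, *Addendum to "Random walk in random groups" by M. Gromov*, Geom. Funct. Anal. 13 (2003).

[Ve1] T. N. Venkataramana, *Cohomology of compact locally symmetric spaces*, Compositio Math. 125 (2001).

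[Ve2] T. N. Venkataramana, *Virtual Betti numbers of compact locally symmetric spaces*, Israel J. Math. 166 (2008).

[Vi] È. B. Vinberg, *Rings of definition of dense subgroups of semisimple linear groups*, Math. USSR Izv. 5 (1971).
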